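\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\rH}{\mathrm H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\dR}{\mathrm{dR}}
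\newcommand{\crys}{\mathrm{crys}}

\title{The integral Tate conjecture for one-cycles in syntomic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d$ over a finite field of characteristic $p>2$. We show that the syntomic cohomology group $\rH^{2d-2}(X,\Z_p(d-1))$ is generated by classes pushed forward from surfaces. There is no hypothesis of ordinarity, liftability or torsion-freeness. It follows that the Tate conjecture for divisors implies the integral Tate conjecture for one-cycles at every prime, including $p$. Finally, assuming finiteness of Tate--Shafarevich groups, we show that the Brauer--Manin obstruction is the only obstruction to zero-cycles of degree one on any smooth projective variety with a regular model over a global function field of odd characteristic.
\end{abstract}

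\maketitle

\tableofcontents

\section*{Introduction}

Let $\mathcal K$ be a global function field of characteristic $p$, and $\mathcal V$ a smooth projective geometrically integral variety over $\mathcal K$. A zero-cycle on $\mathcal V$ gives a zero-cycle $z_v$ over each completion, and global reciprocity says that
\[
\sum_v \mathrm{inv}_v\,\alpha(z_v)=0\qquad\text{for all }\alpha\in\Br(\mathcal V).
\]
A conjecture going back to Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts that there are no other constraints on the $z_v$, see \cite{CT99}. In particular, $\mathcal V$ should have a zero-cycle of degree one whenever it has local ones satisfying these relations. For curves this follows from local and global duality for the Jacobian, provided that its Tate--Shafarevich group is finite \cite{Sai89}. In higher dimensions, Saito reduced the problem to one about a regular model $X$ of $\mathcal V$, which is a smooth projective variety over a finite field. If $X$ has dimension $d$, what is needed is the surjectivity of
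\begin{equation}\label{eqn: cycle}\tag{$*$}
\mathrm{CH}_1(X)\otimes\Z_\ell\longrightarrow \rH^{2d-2}(X,\Z_\ell(d-1)).
\end{equation}
This is the integral Tate conjecture for one-cycles. For $d=2$ it is the usual Tate conjecture for divisors, and it is natural to ask whether this case implies all the others.

For $\ell\neq p$, Schoen \cite{Sch98} proved that it implies the weaker form of the conjecture over the algebraic closure. Scavia and Suzuki \cite{SS26} recently proved that it implies the surjectivity of \eqref{eqn: cycle} when $p>2$, the variety $X$ lifts to the Witt vectors, and $\ell$ lies outside a finite set containing $p$. There are also unconditional results for $\ell\neq p$, notably that of Tian and Xu \cite{TX26} for separably rationally connected fibrations over curves.

Results at primes $\ell\neq p$ can only ever produce zero-cycles of $p$-power degree. To reach degree one we need \eqref{eqn: cycle} for $\ell=p$, where the target is syntomic cohomology. The relevant duality theorems are due to Milne \cite{Mil76,Mil86} over finite fields, and Lazda \cite{Laz26} has proved local Tate duality with arbitrary lisse $F$-gauge coefficients. That work was the motivation for this article, although we will only need Milne's theorems. Our aim is to supply the geometric input that duality alone does not give.

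\begin{theoremu}[\ref{theo: main}]
Let $X$ be a smooth projective variety of dimension $d$ over a finite field of characteristic $p>2$, and let $\ell$ be any prime, possibly equal to $p$. Then $\rH^{2d-2}(X,\Z_\ell(d-1))$ is generated by the pushforwards of the groups $\rH^2(S,\Z_\ell(1))$, as $S$ runs over smooth projective surfaces mapping to $X$.
\end{theoremu}

This is unconditional. Its main content is the case $\ell=p$. The other primes come out of the last three sections together with classical Picard--Lefschetz theory, and we include them for the sake of the following application.

\begin{theoremu}[\ref{cor: tate}, \ref{cor: BM}]
Let $p>2$, and assume the Tate conjecture for divisors on surfaces over finite fields of characteristic $p$. Equivalently, assume that Jacobians over global function fields of characteristic $p$ have finite Tate--Shafarevich groups.
\begin{enumerate}
\item The map \eqref{eqn: cycle} is surjective for every $X$ and every prime $\ell$.
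\item If $\mathcal V$ has a regular projective model, for example if $\dim\mathcal V\le 2$, then the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree one on $\mathcal V$.
\end{enumerate}
\end{theoremu}

We do not treat $p=2$, since double covers are used throughout.

Like Schoen, we find Tate classes on hypersurface sections $Y$ of a threefold, by combining Chebotarev's theorem with the fact that the determinant of an isometry can force it to fix a vector. There are two difficulties at $\ell=p$. First, $\rH^2(Y,\Q_p(1))$ has wild monodromy where the Newton polygon jumps, so Lefschetz's proof that the vanishing cycles generate does not apply. Secondly, the dominoes of \cite{IR83} (see also \cite{Zha26}) give the flat cohomology groups positive dimension. Integrality of a Tate class on a special fibre is then not controlled by monodromy.

We deal with the first difficulty in Theorem \ref{theo: PL}, a Picard--Lefschetz theorem in flat cohomology for hypersurface sections of an arbitrary threefold. For the second, we first solve the problem modulo $p^N$, and make the solution constant by moving to an auxiliary threefold. The threefold depends on $N$, but Theorem \ref{theo: domino} bounds the dominoes of its general hypersurface section independently of $N$. For large $N$ they can therefore do no harm.

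Several ingredients are adapted from elsewhere. The Koszul complexes are those of infinitesimal Hodge theory \cite{Gre94}. The filtration in Lemma \ref{lemma: pencil} imitates Oort's canonical filtration \cite{Oor01}, proving ordinarity by degeneration follows Illusie \cite{Ill90}, and Lemma \ref{lemma: abel} is in the spirit of Griffiths's converse to Abel's theorem \cite{Gri76}. The auxiliary threefold comes from the Godeaux--Serre construction, as in \cite{Tot99,ABM21}.

\subsection*{Overview}

In \S\ref{sec: flat} we recall the duality theorems, describe flat cohomology by semilinear algebra, and study the poles of flat cohomology classes in families.

In \S\ref{sec: double} we show that the new cohomology of a general double cover is ordinary, and is spanned by vanishing cycles.

In \S\ref{sec: span} we show that a relative class which is unramified along the discriminant, and whose Hodge class lies in a small rational subspace, must vanish.

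In \S\ref{sec: PL} we combine these results to prove the Picard--Lefschetz theorem, and in \S\ref{sec: domino} we bound the dominoes.

In \S\ref{sec: frob} we use reflections to choose Frobenius elements, and in \S\ref{sec: finite} we prove the main theorem with finite coefficients.

Finally, in \S\ref{sec: main} we prove the main theorem and its applications.

\subsection*{Notations and conventions}

\begin{itemize}
\item Throughout, $k$ is a finite field of characteristic $p>2$, and $\ell$ is a prime. A finite extension of $k$ is \emph{admissible} if its degree is prime to $\ell$. Their union is infinite, so general choices can be made over an admissible extension.
\item Cohomology with coefficients in $\mu_{\ell^n}$ is flat cohomology, and $\Z/p^n(r)=W_n\Omega^r_{\log}[-r]$. We write $\rH^i(Z,Y;\,\cdot\,)$ for the relative cohomology of a morphism $Y\to Z$. Surfaces over $k$ are smooth and projective, but need not be connected.
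\item $Z$ denotes a smooth projective geometrically connected threefold with a very ample bundle $\cO(1)$. On any polarised variety, $R_m=\rH^0(\cO(m))$, and $\omega$ and $\Theta$ are the canonical and tangent bundles. The Cartier operator is $C$.
\item The integer $m$ is always large. We use without comment the vanishing of $\rH^i(\mathcal F(m))$ for $i>0$, and of $\rH^i(\mathcal F(-m))$ below the top degree, for the finitely many bundles $\mathcal F$ involved. Before \S\ref{sec: main}, `bounded' means bounded independently of $m$.
\item $\Fil^i$ and $\Conj_i$ are the Hodge and conjugate filtrations on de Rham cohomology. The Gauss--Manin connection is $\nabla$, and its associated graded for $\Fil$ is $\KS$.
\end{itemize}

\section{Flat cohomology and Hodge cohomology}\label{sec: flat}

\subsection{Duality}\label{sec: duality}

Let $X$ be smooth and projective of dimension $d$ over $k$. The groups $\rH^i(X,\mu_{\ell^n})$ are finite, and $\rH^{2d-2}(X,\Z_\ell(d-1))$ is the Pontryagin dual of $\rH^3(X,\mu_{\ell^\infty})$. For $\ell=p$ this is \cite[Theorem 1.14]{Mil86}. In particular $\rH^{2d-2}(X,\Z_\ell(d-1))$ is finitely generated, and pushforward is dual to pullback. For a surface $S$ we write $\int_S\beta\cup u\in\ell^{-n}\Z/\Z$ for the perfect pairing between $\rH^3(S,\mu_{\ell^n})$ and $\rH^2(S,\mu_{\ell^n})$.

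Let $\partial u\in\rH^3(S,\Z_\ell(1))$ be the Bockstein of $u$. For $w\in \rH^2(S,\mu_{\ell^\infty})$, the number $\langle w,u\rangle=\int_S w\cup\partial u$ depends only on the Brauer classes of $w$ and $u$. This is the Artin--Tate pairing. It is skew-symmetric \cite{Mil75}, and it is alternating even for $\ell=2$ \cite{Fen20}.

Now let $S$ be a surface over an algebraically closed field of characteristic $p$. The groups $\rH^i(S,\mu_{p^n})$ are the points of perfect unipotent groups. The group $\pi_0\rH^2$ is self-dual, and the identity components of $\rH^2$ and $\rH^3$ are Serre dual \cite{Mil76}. The module $\rH^2(S,\Z_p(1))$ is finitely generated, has the same torsion as $\mathrm{NS}(S)\otimes\Z_p$, and is rationally the part of $\rH^2_\crys$ where Frobenius $\varphi$ acts as $p$ \cite[II.5]{Ill79}. In the limit, $\rH^2(S,\mu_{p^\infty})$ is an extension of the Pontryagin dual of $\rH^2(S,\Z_p(1))$ by a connected unipotent group. The dimension of this group is the domino number $T^{02}$ \cite[IV.3]{IR83}. Since $\rH^2(W\cO)/V=\rH^2(\cO)$, it is at most
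\[
\tau(S):=p_g(S)-\sum_{\lambda<1}(1-\lambda),
\]
where $\lambda$ runs over the slopes of $\rH^2_\crys$, with multiplicity. A connected commutative unipotent group of dimension $\tau$ is killed by $p^\tau$, so we obtain:

\begin{lemma}\label{lemma: exponent}
Let $\cT=\rH^2(S,\Z_\ell(1))/\mathrm{tors}$. The exponents of $\cT^\vee/\cT$, and of the torsion in $\rH^2(S,\Z_\ell(1))$ and $\rH^3(S,\Z_\ell(1))$, are bounded in terms of $\mathrm{NS}(S)_{\rm tors}$ and, if $\ell=p$, of $\tau(S)$.
\end{lemma}

\subsection{Pencils}

\begin{definition}
A \emph{pencil} $E$ over a field $\kappa$ of characteristic $p$ consists of finite dimensional vector spaces $W,H$ and linear maps $a\colon W\to H$ and $b\colon W\to H^{(p)}$. Its group of \emph{solutions} is
\[
\Sol(E)=\{x\in W\otimes\bar\kappa\mid bx=(ax)^{(p)}\},
\]
and $ax$ is the \emph{Hodge class} of $x$. The \emph{defect} of $E$ is $\dim W-\dim H$. We call $E$ \emph{\'etale} if $a$ and $b$ are bijective.
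\end{definition}

A surface $Y$ has a pencil $E(Y)$, with $W=\rH^1(Y,\Omega^1_{\rm cl})$ and $H=\rH^1(Y,\Omega^1)$. Here $a$ comes from the inclusion of closed forms, and $b$ from $C$. The map $\mathrm{dlog}\colon\rH^2(Y_{\bar\kappa},\mu_p)\to\Sol(E(Y))$ is surjective, and its kernel is a connected quotient of $\rH^0(\Omega^1)$. The cup product satisfies $(ax,ay)=(bx,by)$.

\begin{lemma}\label{lemma: pencil}
Every subpencil of $E$ has defect at most $\dim\Sol(E)$. There is a subpencil $E_c=(W_c,H_c)$ attaining this bound, with the following properties.
\begin{enumerate}
\item If $E=E(Y)$, then $H_c$ is isotropic.
\item Let $r\in H^{(p)}$, and take a Galois-stable set of $n$ connected components of the variety $bx-(ax)^{(p)}=r$. Their Hodge classes lie in $H'\otimes\bar\kappa$ for some $\kappa$-subspace $H'$ of dimension at most $\dim H_c+n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows by counting equations. Put $H_0=0$ and $H_{i+1}=a(b^{-1}H_i^{(p)})$. Let $H_c$ be the union of the $H_i$, and $W_c=b^{-1}H_c^{(p)}$. Then (1) follows by induction on $i$. On $E/E_c$ the map $b$ is injective. The equations there are therefore unramified, and have finitely many solutions, all separable over $\kappa$. This gives (2), and $\dim \Sol(E)=\dim\Sol(E_c)$. On $E_c$ the map $a$ is surjective, hence so is $x\mapsto bx-(ax)^{(p)}$. Thus $\dim\Sol(E_c)$ is the defect of $E_c$.
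\end{proof}

\subsection{Hypersurfaces and double covers}\label{sec: koszul}

Let $\Sigma$ be smooth and projective of dimension $r$, and $F$ a section of a line bundle $N$ with smooth zero locus. Let $\cD$ be the sheaf of differential operators of order $\le1$ on $N$, an extension of $\Theta$ by $\cO$. Applying operators to $F$ gives an exact sequence
\[
0\to\Theta(-\log F)\to\cD\to N\to0,
\]
whose connecting map is the Kodaira--Spencer map. For a line bundle $L$, let $\cR(L)$ be the first hypercohomology group of $\cD\otimes L\otimes N^{-1}\to L$. It contains $\rH^0(L)/J$, where $J$ is the space of sections of the form $\partial F$. The Koszul complex of $\cD\to N$ gives maps
\[
\rho\colon\cR(L)\to\rH^r(L\otimes\omega^{-1}\otimes N^{-r-1})
\]
commuting with multiplication by sections. The map $\rho$ is injective if $\rH^i(\wedge^{i+1}\cD\otimes L\otimes N^{-i-1})=0$ for $0<i<r$.

If $r=2$, $N=\cO(2m)$, and $A\in\rH^0(\omega(m))$ is not divisible by $F$, then
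\begin{equation}\label{eqn: trivial}
\dim\{\xi\in R_{2m}\mid \xi A\in J\}\le h^0(\Omega^1(m))+1.
\end{equation}
Indeed, $\partial F$ modulo $F$ depends only on the symbol of $\partial$, which is a section of $\Theta\otimes\omega(m)=\Omega^1(m)$.

A smooth $Y\in|\cO_Z(m)|$ satisfies
\begin{equation}\label{eqn: lef}
\rH^j(Z,Y;\Omega^i)=0\qquad(i+j<3).
\end{equation}
Hence $\rH^3(Z,Y;\mu_p)$ is geometrically the group of solutions of the \emph{relative pencil}, with $W=\rH^2(Z,Y;\Omega^1_{\rm cl})$ and $H=\rH^2(Z,Y;\Omega^1)$. Inside $\rH^3_\dR(Z,Y)$ we have $W\subset\Fil^1\cap\Conj_1$ and $\Conj_0=\rH^3(\cO_Z(-Y))^{(p)}$, and $b$ is the projection to $\Conj_1/\Conj_0\subset H^{(p)}$. The map $\KS_\xi$ on $H$ is the injection $H\to\rH^3(\cO_Z(-2m))$ followed by multiplication by $\xi\in R_m$. In particular the $\KS_\xi$ are jointly injective on $H$.

For $f\in R_m$, $g\in R_{2m}$ and a scalar $t$, consider the surface
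\begin{equation}\label{eqn: family}
f=tz,\qquad z^2=g
\end{equation}
in the total space of $\cO_Z(m)$. For $t\neq0$ this is the hypersurface $f^2=t^2g$ of $Z$. For $t=0$ it is a double cover of $Y=\{f=0\}$. Since $p$ is odd, the cohomology of the double cover is the direct sum of that of $Y$ and a complement, the \emph{Prym part}. Its Hodge cohomology groups $\rH^j(Y,\Omega^i(\log g)(-m))$ vanish unless $i+j=2$.

When $Y$ or the branch curve has a node, we replace all surfaces by their minimal resolutions. The Prym part is still concentrated in degree two. By semicontinuity, \eqref{eqn: lef} holds for the resolution of the generic singular member of $|\cO_Z(m)|$ whenever $m$ is even.

\subsection{Poles and nodes}

The next two lemmas apply both to the relative pencil and to the Prym part. Let $O$ be the local ring of a prime divisor in the parameter space, with fraction field $K$. If the divisor is the discriminant, with equation $s$, then its generic member has one node, and the family has a simultaneous resolution over $O'=O^{\rm sh}[\sqrt s]$. Otherwise put $O'=O$. Let $\kappa$ be the residue field of $O'$.

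As there is no cohomology in lower degree, $W$, $H$ and de Rham cohomology are torsion-free over $O'$, and their reductions embed in the corresponding groups for the special fibre. `Integral' refers to these lattices, and to any extension of the valuation to $\bar K$.

\begin{lemma}\label{lemma: pole}
Let $H'\subset H_K$ be a subspace, and $W'=W_{O'}\cap b^{-1}H'^{(p)}$. Suppose that $a$ is not injective on $W'\otimes\kappa$. Then the special fibre has a non-zero class $x\in\Fil^2$ whose derivatives $\nabla_\xi x$, for $\xi$ a derivation of $\kappa$, span a space of dimension at most $\dim H'+\dim(\Conj_0\cap\Fil^1)$.

The hypothesis holds if some solution with Hodge class in $H'\otimes\bar K$ is not integral.
\end{lemma}

\begin{proof}
Take $x\ne0$ in the kernel of $a$ on $W'\otimes\kappa$, and let $H'_\kappa$ be the reduction of $H'\cap H_{O'}$. Then $\nabla_\xi x\in\Fil^1$ by transversality. The conjugate filtration is horizontal, and $\nabla$ induces the canonical connection on $H^{(p)}$. So $\nabla_\xi x$ lies in $\Conj_1$, and projects into $H_\kappa'^{(p)}$. This gives the bound.

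For the last claim, write the solution as $x/\lambda$, with $x$ primitive and $\lambda$ a non-unit. Then $\lambda^{p-1}bx=(ax)^{(p)}$, so $a$ kills the reduction of $x$.
\end{proof}

\begin{lemma}\label{lemma: node}
At the discriminant, let $y$ be an integral solution which is fixed by inertia. Then $\KS_\xi(ay)$ is integral for every derivation $\xi$ of $O$.
\end{lemma}

\begin{proof}
We have to show that $c=\KS_{\partial/\partial\sqrt s}(ay)$ is divisible by $\sqrt s$. Modulo $s$, the family of nodal surfaces is constant. On the special fibre, the Kodaira--Spencer class of $\partial/\partial\sqrt s$ is therefore supported on the exceptional curve $\delta$. So $\KS_{\partial/\partial\sqrt s}$ factors through $\rH^1(\Omega^1)$ of the formal neighbourhood of $\delta$, which is the line $\rH^1(\delta,\Omega^1_\delta)$.

Modulo $\sqrt s$, the class $y$ is a solution on a constant family. Its restriction $u$ to $\delta$ satisfies $u^p=u$, so $u\in\F_p$. Thus each coordinate of $c$, in a basis defined over $O$, is either a unit or divisible by $\sqrt s$. But $c/\sqrt s$ is fixed by inertia, so the valuations of its coordinates lie in $\Z[1/p]$, and cannot be $-1/2$.
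\end{proof}

\section{Double covers}\label{sec: double}

In this section the ground field is algebraically closed, and $e=(p-1)/2$.

\subsection{Ordinarity}

\begin{proposition}\label{prop: ordinary}
Let $\Sigma$ be a smooth projective polarised variety of dimension $r\le2$. For $m\gg0$ and general $g\in R_{2m}$, the operator $T_g(A)=C(g^eA)$ on $\rH^0(\omega(m))$ is bijective.
\end{proposition}

\begin{proof}
For $r=0$ it suffices that $g$ vanishes nowhere. We use induction on $r$.

\emph{Step 1. For $m\gg0$ and generic $g$, we have $C(g^{e-1}\rH^0(\omega(3m)))=\rH^0(\omega(m))$.}
Suppose that a linear form $\lambda\ne0$, defined over the function field of $R_{2m}$, kills this image. Define $\lambda_j(A)=\lambda(C(g^{e-j}A))$ on $\rH^0(\omega((2j+1)m))$. Then $\lambda_1=0$, while $\lambda_e\neq0$ because $C$ is surjective. Let $j\geq2$ be minimal with $\lambda_j\neq0$.

The form $\lambda_j$ kills multiples of $g$. Since $C$ kills $d(g^{e-j+1}\eta)$, it kills all of $J$. But $\rho$ embeds the quotient by $J$ in $\rH^r(\cO((2j-2r-1)m))$. So $r=j=2$, and $\lambda_2=\langle A,\rho(\cdot)\rangle$ for some non-zero $A\in\rH^0(\omega(m))$.

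Differentiating $\lambda_1=0$ in a direction $\xi\in R_{2m}$ shows that $\lambda_2(\xi\,\cdot)$ factors through $C(g^{e-1}\,\cdot)$. These forms therefore span at most $h^0(\omega(m))$ dimensions. On the other hand, $\lambda_2(\xi\,\cdot)=\langle\cdot,\rho(\xi A)\rangle$ vanishes only if $\xi A\in J$. By \eqref{eqn: trivial},
\[
h^0(\cO(2m))\le h^0(\Omega^1(m))+h^0(\omega(m))+1.
\]
This is false, as the leading terms are in the ratio $4:2:1$.

\emph{Step 2. A degeneration.}
Fix $m_1\gg0$ and a general $g_1\in R_{2m_1}$. Let $h$ be a product of $n\gg0$ general linear forms, defining hyperplane sections $\Gamma_i$. Put $m=m_1+n$ and $g_0=g_1h^2$.

The operator $T_{g_0}$ acts on $h\rH^0(\omega(m_1))$ as $T_{g_1}$. It is bijective on the quotient, by taking residues along the intersections of the $\Gamma_i$ and using the induction hypothesis. So $\ker T_{g_0}=h\ker T_{g_1}$, and a non-zero form $\lambda$ killing the image of $T_{g_0}$ is non-zero on $h\rH^0(\omega(m_1))$.

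We claim that for every such $\lambda$, and every non-zero $A_1\in\ker T_{g_1}$, there is a $\xi\in R_{2m}$ with $\lambda(C(g_0^{e-1}\xi hA_1))\neq0$. Granting this, the derivative of $g\mapsto T_g$ gives a linear space of maps $\ker T_{g_0}\to\operatorname{coker}T_{g_0}$ in which an element of maximal rank is invertible. So $\det T_g$ is not identically zero.

\emph{Step 3. Proof of the claim.}
Suppose it fails. Let $\mu=\lambda(C(g_1^{e-1}h^{p-2}\,\cdot))$, a form on $\rH^0(\omega(3m_1+2n))$. It kills $A_1R_{2m}$. As in Step 1, it kills the sections $(\partial g_0)/h$. By Step 1 it is non-zero on $h^2\rH^0(\omega(3m_1))$.

The map $\partial\mapsto(\partial g_0)/h$ has kernel $\Theta(-\log g_1h)$, and its image is the twisted ideal of the nodes of $g_1h$, which contains $h$. So $\mu$ defines a form on $\rH^1(\Theta(-\log g_1h)\otimes\omega(m))$, that is, a class
\[
\epsilon\in\rH^{r-1}(\Omega^1(\log g_1h)(-m)).
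\]
It satisfies $A_1\epsilon=0$, and its image under multiplication by $h$ in $\rH^{r-1}(\Omega^1(\log g_1)(-m_1))$ is non-zero. For $r=1$ this is absurd.

For $r=2$, the class $\epsilon$ is the boundary of a section on the curve $\Xi=\{A_1=0\}$. The image of this section is a non-zero $s\in\rH^0(\Xi,\Omega^1(\log g_1)\otimes\omega)$, which pulls back to zero as a form on each $\Gamma_i$. For a given pair $(\Xi,s)$, a general hyperplane does not have this property, as one sees from the leading term of $s$ along a component of $\Xi$. The pairs $(\Xi,s)$ form a family of finite type which does not depend on $n$. So for $n$ large and the $\Gamma_i$ general there is no such pair.
\end{proof}

We return to the threefold $Z$. For $f\in R_a$ and $g\in R_{2b}$, let $T_{f,g}$ be the operator $A\mapsto C(f^{p-1}g^eA)$ on $\rH^0(\omega_Z(a+b))/f\rH^0(\omega_Z(b))$. Suppose that $b$ is large, $g$ is general, and $f$ is a product of any number of general linear forms. Then $T_{f,g}$ is bijective, by taking residues along the strata of $f=0$ and applying Proposition \ref{prop: ordinary} to each. For $a=b=m$, it is the Cartier operator on the $2$-forms in the Prym part.

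\begin{corollary}\label{cor: ordinary}
The Prym part is ordinary, and its pencil is \'etale, in each of the following cases: $(f,g)$ is generic; $Y$ is the generic nodal surface and $g$ is generic; $Y$ is generic and the branch curve is the generic nodal curve.
\end{corollary}

\begin{proof}
It is enough that $T_{f,g}$ is bijective. This is an open condition, and the discriminants are irreducible. The first two cases follow by specialising $f$ to a product. For the third, specialise $g$ to $g_1h^2$ with $h$ linear, and note that $T_{f,g_1h^2}$ is a quotient of $T_{fh,g_1}$.
\end{proof}

\subsection{Vanishing cycles}\label{sec: vanishing}

Suppose that the flat cohomology of a family forms a local system across the simultaneous resolution of a node. The exceptional curve then deforms to a \emph{vanishing cycle} $\delta$, with $(\delta,\delta)=-2$, and inertia acts through the reflection
\[
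s_\delta(x)=x+(x,\delta)\delta .
\]
Indeed, $\sqrt s\mapsto-\sqrt s$ induces the flop in $\delta$, whose graph specialises to the sum of the diagonal and $\delta\times\delta$. This gives the formula in crystalline and de Rham cohomology. With $\mu_p$-coefficients, a class and its transform agree away from $\delta$. So they differ by a multiple of $\delta$, which can be read off in de Rham cohomology.

Let $P$ be the Prym part of $\rH^2(\Z_p(1))$ for generic $(f,g)$. By Corollary \ref{cor: ordinary} it is a unimodular lattice, $P/p$ is the group of solutions of the Prym pencil, and nodes of the branch curve give vanishing cycles in $P$. Up to sign these are all conjugate.

\begin{proposition}\label{prop: prym}
The vanishing cycles span $P$, and the Galois module $P/p$ is irreducible.
\end{proposition}

\begin{proof}
A Galois-stable subspace of $P/p$ either contains all the vanishing cycles, or is orthogonal to them. So it suffices to show that their orthogonal complement is zero. Suppose it has a basis $y_1,\dots,y_r$ with $r>0$. The Hodge classes $ay_i$ are linearly independent, and their span descends to a subspace $H'$ over the function field.

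Put $\nu=m^3\deg(Z)/6$. Up to $O(m^2)$, we have
\[
h^0(\omega_Y(m))=h^0(\cO_Y(2m))=7\nu,\qquad h^0(\Omega^1_Y(m))=3\nu,\qquad h^1(\Omega^1_Y(-m))=\nu .
\]
In the $g$-directions, $\KS_\xi$ is the connecting map $H\to\rH^2(\cO_Y(-3m))$ followed by multiplication by $\xi$. The common kernel is $\rH^1(\Omega^1_Y(-m))$. By the conormal sequence, the $f$-directions are jointly injective on this kernel.

We can therefore choose $r$ linear forms $\lambda_i=\langle\KS_{\xi_i}(\cdot),A_i/z\rangle$, with $\xi_i$ and $A_i$ constant, which are independent on $H'$ and use at most $\nu+O(m^2)$ of the $f$-directions. Then
\[
\Phi=\det(\lambda_i(ay_j))^{p-1}
\]
is a non-zero rational function of $(f,g)$. It is homogeneous in $g$: a row has degree $-1/2$ for an $f$-direction, and $-3/2$ for a $g$-direction.

We now view $\Phi$ as a function of $g$. By Lemma \ref{lemma: node} it has no pole along the discriminant. Let $D$ be another prime divisor, with valuation $v$. Take determinants of $a$ and $b$ from the lattice $W'$ of Lemma \ref{lemma: pole} to the saturated lattices in $H'$ and $H'^{(p)}$. The equations $by_j=(ay_j)^{(p)}$ give
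\[
v(\Phi)\geq v(\det b)-v(\det a)\geq -v(\det a).
\]
The cokernel of $a$ on $W'$ embeds in $H/aW$, which embeds in $\rH^2_\dR/(\Conj_1+\Fil^2)$. So $v(\det a)\le v(\det T_{f,g})$, and $\Phi\cdot\det T_{f,g}$ is a polynomial in $g$. Comparing degrees gives $3r-2\nu\le7\nu+O(m^2)$, that is,
\[
r\le3\nu+O(m^2).
\]

Since $\Phi$ has negative degree, it has a pole along some $D$, and Lemma \ref{lemma: pole} applies there. The corank of $T_{f,g}$ at the generic point of $D$ is $O(m^2)$. Indeed, $D$ meets the conic $g=g_1h^2$, where $h$ moves in a line of linear forms. At every point of this conic, $T_{f,g}$ acts bijectively on the multiples of $h$.

We thus find a non-zero form $A/z$ whose derivatives along $D$ span at most $3\nu+O(m^2)$ dimensions. If $g$ does not divide $A$, then their Hodge classes are the $\xi A$ modulo $J$, which span at least $4\nu-O(m^2)$ dimensions by \eqref{eqn: trivial}. If $A=gA'$, then $A'$ lies in a space of bounded dimension, modulo which the derivatives are the forms $\xi A'/2z$. These span $7\nu-O(m^2)$ dimensions. Both cases are contradictory.
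\end{proof}

\section{Relative classes with small span}\label{sec: span}

In this section we work over $\bar k$, and $m$ is even. Put $n=\lceil m^{3/4}\rceil$.

\begin{lemma}\label{lemma: fields}
For $F\in R_m$ outside a subset of codimension two, and for every $\Sigma\in|\cO_Z(n)|$, no non-zero section $\partial$ of $(\cD\otimes\omega_Z(n))|_\Sigma$ satisfies $\partial F=0$.
\end{lemma}

\begin{proof}
Filter $\cO_\Sigma$ by line bundles on its prime components. A prime divisor of degree $e$ is cut out generically by hypersurfaces of degree $e$. So a section $\partial$ as in the statement gives a prime divisor $\Sigma_1$ of degree $e=O(n)$, and a non-zero section $\partial_1$ of $(\cD\otimes\omega_Z(n'))|_{\Sigma_1}$ killing $F$, where $n'=O(n)$.

The divisors $\Sigma_1$ depend on $O(e^3)$ parameters. The sections $\partial_1$ depend on $O(en^2)$ parameters, since $h^0(\Sigma_1,\cO(j))=O(ej^2)$. Now fix $(\Sigma_1,\partial_1)$. Choose $F_0$ of degree $m_0\le p$, with $m_0\equiv m\bmod p$, such that $\partial_1F_0\neq0$. Then $\partial_1(F_0s^p)=s^p\partial_1F_0$. The rank of $F\mapsto\partial_1F$ is therefore at least the Hilbert function of $\Sigma_1$ in degree $(m-m_0)/p$. By projecting birationally to $\PP^3$, this is at least $cem^2$ for a constant $c>0$. As $n=o(m)$, the lemma follows.
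\end{proof}

\begin{lemma}\label{lemma: rank}
Fix $c>0$, and take $m\gg0$. Let $Y$ be the generic member of a prime divisor in $|\cO_Z(m)|$, resolved if it is nodal. For every non-zero $x\in\Fil^2\rH^3_\dR(Z,Y)$, the derivatives $\nabla_\xi x$ span more than $cm^2$ dimensions.
\end{lemma}

\begin{proof}
We use the directions $\xi\in R_m$ which are tangent to the divisor, and which vanish to order two at the node if there is one. They form a subspace of bounded codimension. Let $\psi$ be the class of $x$ in $\rH^1(Z,Y;\Omega^2)=\cR(\omega_Z(m))$. If $\psi=0$, then $x$ comes from a $3$-form $\alpha$ on $Z$. The class of $\nabla_\xi x$ in $\cR(\omega_Z(m))$ is then $\pm\xi\alpha$, and we are done.

So suppose that $\psi\neq0$ and that the lemma fails. Away from the node, $\KS_\xi\psi$ is the image of $\xi\psi\in\cR(\omega_Z(2m))$ under the first connecting map of the Koszul complex. The kernel of this map is a quotient of $\rH^1(\wedge^2\cD\otimes\omega_Z)$, so has bounded dimension. Hence $I=\{\xi\in R_m\mid\xi\psi=0\}$ has codimension $O(m^2)$.

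Let $U\subset R_{m-n}$ be the product of two base point free systems of dimension four, whose degrees differ by at most one. Their Koszul complexes show that $U\cdot\rH^0(\omega_Z(2m))=\rH^0(\omega_Z(3m-n))$. Dually, no non-zero element of $\rH^3(\cO_Z(n-3m))$ is killed by $U$. If $Y$ is smooth, then $\rho$ embeds $\cR(\omega_Z(m+n))$ in this group. If $Y$ has a node, the same is true up to bounded dimension, since the homology of the Koszul complex has length two. In both cases, the subspace of $\cR(\omega_Z(m+n))$ killed by $U$ has bounded dimension.

Now $\dim U\le16$, and $\dim R_n$ grows faster than $m^2$. So there is a non-zero $s\in R_n$ with $sU\subset I$ and $s\psi=0$. Then $\psi$ is the boundary of a section of $\cD\otimes\omega_Z(n)$ on $\{s=0\}$ which kills $F$. This contradicts Lemma \ref{lemma: fields}.
\end{proof}

\begin{theorem}\label{theo: span}
Let $m\gg0$, let $K$ be the function field of $\PP=|\cO_Z(m)|$, and let $Y$ be the generic member. Let $y\in\rH^3(Z_{\bar K},Y_{\bar K};\mu_p)$ be fixed by all inertia groups above the discriminant. If its Hodge class lies in $H'\otimes\bar K$, for some $K$-subspace $H'$ of dimension at most $m^2$, then $y=0$.
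\end{theorem}

\begin{proof}
The space $\Conj_0\cap\Fil^1$ is the kernel of Frobenius on $\rH^3(\cO_Z(-Y))$. Its dimension is the corank of $A\mapsto C(F^{p-1}A)$ on $\rH^0(\omega_Z(m))$. If $F$ is a product of general linear forms, then a form in the kernel has no residues at the triple points, so the corank is $O(m^2)$. This remains true if one factor $h$ is arbitrary, by restricting to the multiples of $h$. Every divisor in $\PP$ meets a line of such products. So the corank is $O(m^2)$ at the generic point of every divisor.

By Lemmas \ref{lemma: pole} and \ref{lemma: rank}, $y$ is integral at every divisor. By Lemma \ref{lemma: node}, $\KS(ay)$ is then an everywhere integral multisection of
\[
\rH^3(\cO_Z(-m))\otimes\Omega^1_{\PP}(-1).
\]
This bundle embeds in a sum of copies of $\cO_\PP(-2)$. So $\KS(ay)=0$, and $ay=0$. Thus $by=0$ too, and $y$ is an integral multisection of $\Conj_0$, which is a sum of copies of $\cO_\PP(-p)$. Hence $y=0$.
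\end{proof}

\section{Picard--Lefschetz theory in flat cohomology}\label{sec: PL}

Now let $Z$ be defined over $k$. Let $K$ be the function field of $|\cO_Z(m)|$, let $G=\mathrm{Aut}(\bar K/K)$, and let $Y$ be the geometric generic member. Put
\[
B=\pi_0\rH^2(Y,\mu_\ell),\qquad V=\rH^2(Y,\Q_\ell(1)),
\]
and let $B_Z$, $V_Z$ be the images of the corresponding groups for $Z$. Both $B$ and $V$ have non-degenerate pairings. By hard Lefschetz \cite{Del80,KM74}, $V=V_Z\oplus V'$, where $V'=V_Z^\perp$. The classes in $\rH^3(Z_{\bar K},Y;\Z_\ell(1))$ with torsion image on $Z$ form a lattice $\Lambda$ in $V/V_Z\cong V'$.

If $\beta\in\rH^3(Z,\mu_\ell)$ vanishes on $Y$, then the Hochschild--Serre spectral sequence gives a class in $\rH^1(G,B)$. We regard it as a $B$-torsor $A_\beta$ with an action of $G$.

\begin{theorem}\label{theo: PL}
There are arbitrarily large $m$, prime to $\ell$, and even if $\ell=p$, with the following properties.
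\begin{enumerate}
\item Over a dense open subset of $|\cO_Z(m)|$, the identity component of $\rH^2(\mu_\ell)$ of each fibre is that of $Z$, and $B$ and $V$ form local systems.
\item The inertia groups above the discriminant act on $B$ and $V$ by reflections $s_\delta$. The set $\Delta$ of vanishing cycles has orthogonal complement $B_Z$ in $B$.
\item The $\Z_\ell$-span $M$ of $\Delta$ is an integral lattice in $V'$, and $\Lambda=\ell^jM^\vee$ for some $j\in\Z$.
\item Suppose that every element of $G$ has a fixed point on $A_\beta$. Then inertia acts on $A_\beta$ by maps $y\mapsto y+c_\delta(y)\delta$, where $c_\delta$ is affine with linear part $(\,\cdot\,,\delta)$. If $c_\delta(y)=0$ for all $\delta$, then $y$ maps to zero in $A_\beta/B_Z\subset\rH^3(Z_{\bar K},Y;\mu_\ell)$.
\end{enumerate}
\end{theorem}

For $\ell\neq p$ this holds for all large $m$, with $j=0$. It is the Picard--Lefschetz formula, together with Lefschetz's theorem that the thimbles generate the relative homology of $(Z,Y)$; see \cite[XVIII]{SGA7} and \cite[\S4.3]{Del80}.

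For the rest of this section $\ell=p$, and we work over $\bar k$. We take $m=2^im_0$, where $m_0$ is large and prime to $p$. We compare degrees $m$ and $2m$ by letting $t\to0$ in \eqref{eqn: family}, and we freely replace $m_0$ by a later term of the sequence.

\subsection{The identity component}

At $t=0$ the pencil is the sum of $E(Y)$, in degree $m$, and the \'etale Prym pencil. By semicontinuity, $\dim\Sol(E(Y))$ does not increase with $i$. So we may assume it is a constant $\varrho$.

\begin{lemma}\label{lemma: Hc}
The subspace $H_c$ of Lemma \ref{lemma: pencil} has bounded dimension. The identity component of $\rH^2(Y,\mu_p)$ comes from $Z$.
\end{lemma}

\begin{proof}
We show by induction on $i$ that, after any extension of the ground field, a subpencil $(W',H')$ of defect $\varrho$ with $H'$ isotropic has $\dim H'$ at most the value of $h^{1,1}$ in degree $m_0$.

Take such a subpencil in degree $2m$, and form its limit at $t=0$. Its intersection with $E(Y)$ has defect at most $\varrho$. Its projection to the Prym pencil has defect at most $0$. So both bounds are attained, and the projection is \'etale. It is therefore spanned by a Galois-stable subspace of $P/p$. This subspace is not everything, since the Prym part makes up about $7/8$ of $H$, and $H'$ is isotropic. By Proposition \ref{prop: prym} it is zero. The limit thus lies in $E(Y)$, and the induction hypothesis applies.

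The identity component of $\rH^2(Y,\mu_p)$ has a dense set of points over the perfect closure of $K$. These are fixed by inertia, and their Hodge classes lie in $H_c\otimes\bar K$. By Theorem \ref{theo: span}, they vanish in relative cohomology.
\end{proof}

\subsection{Stabilisation}

The defect of $E(Y)$ does not increase with $i$, by semicontinuity. It is at least $-\dim\rH^3(Y,\mu_p)$, which is bounded by duality. So we may assume it is constant.

\begin{lemma}\label{lemma: flat}
Consider a family of surfaces mapping to $Z$ and satisfying \eqref{eqn: lef}, with $\dim W$ constant. Suppose that the identity component of $\rH^2(\mu_p)$ of each fibre comes from $Z$. Then the order of $B$ is lower semicontinuous, and $B$ is a local system wherever its order is constant.
\end{lemma}

\begin{proof}
Pass to perfections, and consider the map of vector groups $\Psi(x)=bx-(ax)^{(p)}$. On each fibre, its cokernel is a connected subgroup of $\rH^3(\mu_p)$. By duality, the image of $\Psi$ is the annihilator of the identity component of $\rH^2(\mu_p)$. The pairing is induced by Serre duality on $H$, and that component comes from $Z$. So the image is the preimage of a constant subgroup under the surjection $H\to\rH^1(Z,\Omega^1)^\vee$.

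This preimage is perfectly smooth over the base, and $\Psi$ maps onto it fibre by fibre. Thus $\ker\Psi$ is flat. Its quotient $B$ by the constant identity component is flat, separated and quasi-finite, and the lemma follows.
\end{proof}

Hence $h^{1,1}(Y)-\dim B$ does not increase with $i$. It is non-negative by B\'ezout's theorem, so we may assume it is constant.

We next stabilise the slopes. Consider the concave function
\[
x\longmapsto p_g(Y)x-\sum_{\lambda<x}(x-\lambda)\qquad(0\le x\le1).
\]
It is non-negative, and is unchanged by adding an ordinary summand. By Grothendieck's specialisation theorem \cite{Kat79} it does not increase with $i$. Its initial slope and its value at $1$ are integers, so they become constant. After that its final slope cannot decrease, so it becomes constant too. Only finitely many polygons then remain, and we may assume that the slopes of $\rH^2_\crys(Y)$ in $(0,1)$ do not depend on $i$.

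Call a surface in our families \emph{typical} if it satisfies \eqref{eqn: lef} and has the generic values of $\dim\Sol$, $\dim W$, $\dim B$ and the Newton polygon. On a family of typical surfaces, $B$ is a local system by Lemma \ref{lemma: flat}, and $V$ is one by \cite{Kat79}. This proves Theorem \ref{theo: PL}(1).

\subsection{The span of the vanishing cycles}

By Corollary \ref{cor: ordinary}, the double cover of the generic $Y$ along the generic nodal curve is typical. The locus in $(f,g,t)$-space where its node persists is a divisor which is not contained in $t=0$. It therefore dominates the discriminant in degree $2m$. By semicontinuity the generic nodal surface of degree $2m$ is typical. So \S\ref{sec: vanishing} gives vanishing cycles and reflections, in both $B$ and $V$. Moreover, the vanishing cycles of $P$ are specialisations of vanishing cycles in degree $2m$.

We may now assume that the generic nodal surface of degree $m$ is typical too. Its generic double cover is then typical, and has two nodes. Each persists along a divisor not contained in $t=0$. So the pullback of a vanishing cycle in degree $m$ is a sum of two vanishing cycles in degree $2m$.

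By Proposition \ref{prop: prym}, the span of $\Delta$ in degree $2m$ therefore contains the orthogonal sum of $P$ and the span in degree $m$, the latter with its pairing doubled. By induction:
\begin{equation}\label{eqn: corank}
\text{in $B$ and in $V$, the span of $\Delta$ contains a unimodular submodule of bounded corank.}
\end{equation}

\begin{proof}[End of the proof of Theorem \ref{theo: PL}]
By \eqref{eqn: corank}, the subgroup $\Delta^\perp\subset B$ has bounded order. By Lemmas \ref{lemma: pencil} and \ref{lemma: Hc}, its Hodge classes lie in a $K$-subspace of bounded dimension. Theorem \ref{theo: span} gives $\Delta^\perp=B_Z$, which proves (2).

In (4), no element of $G$ acts as a non-trivial translation. So inertia acts by an affine involution, which has the stated form. If all $c_\delta(y)$ vanish, then the coset $y+B_Z$ is Galois-stable by (2). The torsor $A_\beta$ is the set of components of an equation $bx-(ax)^{(p)}=r$ with $r$ defined over $K$. The relative Hodge class of $y$ differs from the image of $ax$ by a $K$-rational vector. So Lemma \ref{lemma: pencil} and Theorem \ref{theo: span} apply as before.

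For (3), define $j$ by $\Lambda\cap\Q_p\delta=p^j\Z_p\delta$. Since $s_\delta$ preserves $\Lambda$, we have $(\Lambda,\delta)=p^j\Z_p$. Hence $M$ is integral, and we have a map $\Lambda\to\mathrm{Hom}(M,p^j\Z_p)$, which is rationally surjective. It suffices to show that it is injective modulo $p$. Its kernel $\mathcal N\subset\Lambda/p\subset\rH^3(Z_{\bar K},Y;\mu_p)$ is fixed by inertia, and has bounded dimension by \eqref{eqn: corank}.

Let $\mathfrak M$ be the third relative crystalline cohomology over a Cohen ring of $K$. It is torsion-free by \eqref{eqn: lef}. The parts of $\rH^2_\crys(Y)[1/p]$ of slopes $<1$ and $\le1$ are defined over the Cohen ring. Let $\mathfrak M''\subset\mathfrak M'$ be the saturated submodules of $\mathfrak M$ which they determine. The quotient $\mathfrak M'/\mathfrak M''$ is isoclinic of slope one, so the image of $\Lambda$ in it is defined over a Cohen ring of $K^{\rm sep}$.

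The de Rham classes of $\mathcal N$ therefore lie in a $K$-subspace which contains $\mathfrak M''/p$ with codimension at most $\dim\mathcal N$. The unit root part of $\mathfrak M''/p$ meets $\Fil^1$ trivially, and the number of slopes in $(0,1)$ is bounded. So this subspace meets $\Fil^1$ in bounded dimension. Theorem \ref{theo: span} gives $\mathcal N=0$.
\end{proof}

\section{Bounding the dominoes}\label{sec: domino}

\begin{theorem}\label{theo: domino}
There is an absolute constant $c$ such that, for $m\gg0$ even, the generic $Y\in|\cO_Z(m)|$ satisfies
\[
\tau(Y)\le2h^0(\Omega^2_Z)+c\,\big(h^0(\Omega^1_Z)+h^1(\cO_Z)\big).
\]
\end{theorem}

We work over $\bar k$. Call a $K$-subspace of $\rH^0(\omega_Y)$ \emph{null} if its elements are killed by a power of $C$, and $(\KS_\xi A,\KS_{\xi'}A')=0$ for all its elements $A,A'$ and all $\xi,\xi'$. We will show that dominoes produce a null subspace, and that null subspaces are small.

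\subsection{Null forms}

Fix a line bundle $L$ on $Z$. Let $h_1,\dots,h_m$ be independent generic linear forms, defining surfaces $\Sigma_i\subset Z$.

\begin{lemma}\label{lemma: abel}
Let $m\gg0$. Suppose that $A_i\in\rH^0(\Sigma_i,L(1))$ and $v_i\in\rH^0(\Sigma_i,\Theta_Z\otimes L^2(1))$ satisfy
\[
v_i(h_j)+v_j(h_i)=2A_iA_j\quad\text{on }\Sigma_i\cap\Sigma_j
\]
for all $i,j$, including $i=j$. Then there are $w\in\rH^0(\Theta_Z\otimes L)$ and $\pi\in\rH^0(\wedge^2\Theta_Z\otimes L^2)$ such that $A_i=w(h_i)$ and $v_i=A_iw+\iota_{dh_i}\pi$ for all $i$.
\end{lemma}

\begin{proof}
If this fails for infinitely many $m$, an ultraproduct gives an infinite family of triples $(h_i,A_i,v_i)$ over an algebraically closed field, satisfying the relations but not the conclusion. The $h_i$ are algebraically independent over $\bar k$, hence Zariski dense. So some component $\mathcal X$ of the closure of the family dominates $R_1$. The relation holds between a general point of $\mathcal X$ and any point of the closure.

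Give $(\Omega^1_Z\oplus L\oplus\Theta_Z\otimes L^2)(1)$ the quadratic form $v(\zeta)-A^2$, which is non-degenerate of rank seven. For general $x\in Z$, consider the vectors $(dh,A,v)(x)$ given by general points of $\mathcal X$ with $h(x)=0$. They span an isotropic subspace which maps onto the cotangent space. It has dimension at most three, so it is the graph of a linear map $\phi(x)$. Isotropy says exactly that $\phi(x)$ is given by a pair $(w(x),\pi(x))$ as in the statement.

In local frames, the matrix $\phi^{(q)}$ of $q$th powers is a rational function of $x$, for some power $q$ of $p$. If $q>1$, differentiate the identity $\phi^{(q)}dh^{(q)}=(A,v)^{(q)}$ along $\{h=0\}$. We find that, for every tangent vector $\theta$, each row of $\partial_\theta\phi^{(q)}$ is proportional to $\theta^{(q)}$. These rows are linear in $\theta$, so they vanish. Thus we may take $q=1$.

The rational map $\phi$ has no poles, because $\phi(dh)$ is regular on $\{h=0\}$ for general $h$. Finally, each $(dh_i,A_i,v_i)$ is isotropic and orthogonal to the graph of $\phi$, so lies in it. This is a contradiction.
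\end{proof}

\begin{proposition}\label{prop: null}
For $m\gg0$ even, a null subspace has dimension at most $h^0(\Omega^2_Z)$.
\end{proposition}

\begin{proof}
Write the generic equation as $F=f+tg$ over a power series ring in $t$, where $f=h_1\cdots h_m$ and $g$ is generic. Let $A$ be an integral element of the null subspace. It suffices to show that its reduction $\bar A$ has the form $w(f)$, for some $w\in\rH^0(\Theta_Z\otimes\omega_Z)$. Since $\bar A$ is killed by a power of $C$, it vanishes at the triple points of $\{f=0\}$.

Fix $c'$ large, independently of $m$. Put $L=\omega_Z(c')$, and take $s\in R_{c'}$. The normal sequence of $Y$ and its exterior square give connecting maps
\[
\rH^0(Y,L^2(2m))\to\rH^1(\Theta_Y\otimes L^2(m))\to\rH^2(\wedge^2\Theta_Y\otimes L^2).
\]
With $\omega_Z$ in place of $L$, the image of $A^2$ is the linear form $\xi\xi'\mapsto\pm(\KS_\xi A,\KS_{\xi'}A)$, which is zero. So $(sA)^2$ maps to zero. The second map is injective, because $\rH^1(Y,\wedge^2\Theta_Z\otimes L^2)=0$. Hence $(sA)^2=v(F)$ for some $v\in\rH^0(Y,\Theta_Z\otimes L^2(m))$.

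Choose $v$ with a pole of minimal order $r\geq0$ in $t$. Lift $sA$ to a section $A_0+tA_1+\cdots$ on $Z$, and $t^rv$ to an operator $\partial=\partial_0+t\partial_1+\cdots$, in such a way that
\[
\partial F=t^r(A_0+tA_1+\cdots)^2.
\]
Let $v_0$ be the symbol of $\partial_0$. We claim that $\partial_0$ vanishes on each curve $\Gamma=\Sigma_i\cap\Sigma_j$.

The constant term says that $\partial_0f=A_0^2$ if $r=0$, and $\partial_0f=0$ otherwise. In the first case $A_0$ vanishes on $\Gamma$. In both cases $\partial_0f$ vanishes to order two along $\Gamma$, so $v_0$ is tangent to $\Gamma$. At a triple point $v_0$ is tangent to three independent curves, so it vanishes. With $h=f/h_ih_j$, we can therefore write $v_0|_\Gamma=h\theta$ and $A_0|_\Gamma=h\alpha$. Here $\theta$ and $\alpha$ are sections of line bundles on $\Gamma$ of bounded degree.

The coefficient of $t$ gives $\partial_0g=h^2\alpha'^2$ on $\Gamma$, where $\alpha'=\alpha$ if $r=1$, and $\alpha'=0$ otherwise. Thus
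\[
\theta(g)\equiv h\alpha'^2\pmod g.
\]
The existence of a non-zero solution $(\theta,\alpha')$ is a closed condition on $g|_\Gamma\neq0$. It fails for the square of a general section $g_1$: first $\alpha'$, and then $\theta$, must vanish at all the zeros of $g_1$. So $\theta=\alpha'=0$. Now $\partial_0|_\Gamma$ has order zero and kills $g$, which proves the claim.

It follows that $v_0|_{\Sigma_i}=(f/h_i)v_i$ for some $v_i$. If $r=0$, write $A_0|_{\Sigma_i}=(f/h_i)A_i'$, and otherwise put $A_i'=0$. The constant term of our equation, restricted to $\Sigma_i$ and expanded to second order along each $\Gamma$, gives the relations of Lemma \ref{lemma: abel} for $(A_i',v_i)$.

If $r>0$, we get $v_0=\iota_{df}\pi$ on $\{f=0\}$. Then $v-t^{-r}\iota_{dF}\pi$ has a smaller pole, which is impossible. So $r=0$, and $s\bar A=w_s(f)$ for some $w_s\in\rH^0(\Theta_Z\otimes L)$. For coprime $s,s'$, the vector field $s'w_s-sw_{s'}$ has bounded degree and is tangent to every $\Sigma_i$, so it vanishes. Hence $w_s=sw$, and $\bar A=w(f)$.
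\end{proof}

\subsection{Proof of Theorem \ref{theo: domino}}

We write $O(1)$ for a quantity bounded by an absolute multiple of $h^0(\Omega^1_Z)+h^1(\cO_Z)$. This bounds the number of generators of the torsion in $\rH^2_\crys(Y)$ and $\rH^3_\crys(Y)$. It also bounds the ranks of the differentials in the Hodge and conjugate spectral sequences of $Y$.

Let $N=\rH^2_\crys(Y_{\bar K})/\mathrm{tors}$, a self-dual lattice, and put $N'=p\varphi^{-1}N$. Then $pN\subset N'\subset p^{-1}N$, and the spaces $N/(N\cap N')$ and $N'/(N\cap N')$ are dual. Their dimension $n$ is the rank of $\varphi$ on $N/p$. Since $\varphi$ acts on $\rH^2_\dR$ as the composite of the two edge maps through $\rH^2(\cO)$, we have $n\geq p_g-O(1)$. Put $\sigma=\sum_{\lambda<1}(1-\lambda)$.

Choose a maximal Galois-stable integral lattice $P_0\subset V$, so that $pP_0^\vee\subset P_0$. Let $\cA\subset N[1/p]$ be the sum of the part of slope $<1$ and the span of $P_0$ over the Witt vectors. Then $\varphi\cA=p\cA$ and $p\cA^\vee\subset\cA\subset\cA^\vee$.

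Let $n_1$ be the dimension of the image of $N\cap\cA$ in $N/(N\cap N')$. By taking the determinant of $\varphi/p$ on $\cA[1/p]$, the image of $N'\cap\cA$ in $N'/(N\cap N')$ has dimension $n_1-\sigma$. By duality, the image of the larger module $N'\cap(N+\cA^\vee)$ has dimension $n-n_1$. Hence
\[
n-n_1\geq(n-\sigma)/2\geq\tau(Y)/2-O(1).
\]

Let $\mathcal E\subset\rH^2_\crys/p\subset\rH^2_\dR$ be the preimage of the reduction of $p\cA^\vee\cap N$. It is isotropic. It is also defined over $K$ and horizontal. Indeed, the slope filtration is horizontal over a Cohen ring of $K$, and its slope one piece is spanned by the horizontal sections $V$.

Multiplying by $p$, the previous inequality gives a subspace of $\mathcal E$, of dimension at least $\tau(Y)/2-O(1)$, whose elements come from $pN'$. These are orthogonal to the reduction of $N\cap N'$. That reduction contains the image of $\Fil^1\cap\rH^2_\crys/p$, because $\varphi$ kills $\Fil^1$. As $(\Fil^1)^\perp=\Fil^2$, we get
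\[
\dim(\mathcal E\cap\Fil^2)\geq\tau(Y)/2-O(1).
\]

The space $\mathcal E$ is orthogonal to the unit root part of $\rH^2_\crys/p$. So, after passing to a subspace of codimension $O(1)$, the $2$-forms with class in $\mathcal E$ are killed by a power of $C$. Their derivatives lie in the isotropic space $\mathcal E$, so they form a null subspace. Proposition \ref{prop: null} now finishes the proof. \qed

\section{Choosing Frobenius elements}\label{sec: frob}

Let $\ell$ be arbitrary again, and take $m$ as in Theorem \ref{theo: PL}. Say that $\sigma\in G$ has \emph{degree one} if it acts on $\bar k$ as the Frobenius of $k$. By Chebotarev's theorem, any $\sigma\in G$ agrees in a given finite quotient with the Frobenius of a member of $|\cO_Z(m)|$, defined over a finite extension $k'$ and lying in a given dense open set. If $\sigma$ has degree one, we can take $k'$ admissible.

We will use the following observation, for $B$ and for $V'$. If $\delta$ is not orthogonal to the fixed space of $\sigma$, then $\delta$ is not in the image of $\sigma-1$. A fixed vector $x$ of $s_\delta\sigma$ satisfies $(\sigma-1)x=(x,\delta)\delta$, so it is fixed by $\sigma$ and orthogonal to $\delta$. Thus $s_\delta\sigma$ has a strictly smaller fixed space than $\sigma$.

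\begin{proposition}\label{prop: level one}\leavevmode
\begin{enumerate}
\item There is a smooth member $Y_0$, over an admissible extension $k'$, such that $\rH^2(Z_{k'},\mu_\ell)\to\rH^2(Y_0,\mu_\ell)$ is bijective.
\item If $\beta\in\rH^3(Z,\mu_\ell)$ vanishes on all smooth members over all finite extensions of $k$, then $\beta=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\sigma$ of degree one with $B^\sigma$ minimal. Then $B^\sigma\subset\Delta^\perp=B_Z$. Part (1) follows from the Hochschild--Serre spectral sequence, because $Z$ and $Y_0$ have the same geometric $\rH^1(\mu_\ell)$, and the same identity component of $\rH^2(\mu_\ell)$.

In (2), $\beta$ vanishes on the geometric generic member by constructibility. By Chebotarev's theorem, every element of $G$ has a fixed point on $A_\beta$. Let $y$ be fixed by $\sigma$, and let $y+x$ be fixed by $s_\delta\sigma$. Then
\[
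(\sigma-1)x=\lambda\delta,\qquad\lambda=(x,\delta)+c_\delta(y).
\]
If $\lambda=0$, then $x\in B_Z$ and $(x,\delta)=0$. If $\lambda\neq0$, then $(x,\delta)=\lambda$, because $\sigma$ preserves the square of $x$; for $\ell=2$ we use the Pontryagin square. In both cases $c_\delta(y)=0$.

By Theorem \ref{theo: PL}(4), $y$ maps to zero in relative cohomology. So $\beta$ is geometrically trivial, and by Lang's theorem it is a class in $\rH^1(k,B_Z)$. The corresponding $B_Z$-torsor contains $y$, which is fixed by $\sigma$. Hence $\beta=0$.
\end{proof}

\begin{lemma}\label{lemma: resolvent}
There is a $\sigma\in G$ of degree one such that $\sigma-1$ is invertible on $V'$, and the vectors $x_\delta=(\sigma-1)^{-1}\delta$ lie in $M^\vee$. Every element of $G$ close enough to $s_\delta\sigma$ fixes a vector of $V'$ close to $x_\delta$.
\end{lemma}

\begin{proof}
Since $\Delta$ spans $V'$, there are elements of degree one with $\sigma-1$ invertible. Choose one for which the valuation of $\det(\sigma-1)\in\Z_\ell$ is minimal. As $\sigma$ is an isometry,
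\[
(x_\delta,\delta')+(x_{\delta'},\delta)=-(\delta,\delta').
\]
The map $s_{\delta'}s_\delta-1$ has rank at most two. So, with $r=(x_{\delta'},\delta)$,
\[
\frac{\det(s_\delta s_{\delta'}\sigma-1)}{\det(\sigma-1)}=\det\begin{pmatrix}0&-r\\ r&-(\delta,\delta')r\end{pmatrix}=r^2.
\]
Minimality gives $r\in\Z_\ell$, which is the first claim.

The fixed space of $s_\delta\sigma$ on $V'$ is the line through $x_\delta$. The determinant of an isometry determines the parity of the dimension of its fixed space. So nearby elements also fix exactly a line, and this line varies continuously.
\end{proof}

\section{Finite coefficients}\label{sec: finite}

From now on $X$ is smooth, projective and geometrically connected over $k$, of dimension $d\geq3$.

\subsection{Moving a class on a surface}

\begin{proposition}\label{prop: move}
Let $S\to X$ be a morphism from a surface, and $u\in\rH^2(S,\mu_{\ell^n})$. After an admissible extension of $k$, there are a polarised threefold $Z\to X$ and a class $u_Z\in\rH^2(Z,\mu_{\ell^n})$ with the following properties.
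\begin{enumerate}
\item For every finite extension $k'$, every smooth $Y\in|\cO_Z(m)|$ over $k'$, and every $\beta\in\rH^3(X_{k'},\mu_{\ell^n})$, we have $\int_Y\beta\cup u_Z=m\int_{S_{k'}}\beta\cup u$.
\item Over any finite or algebraically closed extension of $k$, the group $\Br(Z)[\ell^\infty]$ is generated by $\Br(X)[\ell^\infty]$ and $u_Z$.
\item $Z$ and $X$ have the same $h^0(\Omega^1)$, $h^0(\Omega^2)$ and $h^1(\cO)$. The Galois module $\rH^2(Z_{\bar k},\Z_\ell(1))$ is the direct sum of $\rH^2(X_{\bar k},\Z_\ell(1))$ and a permutation module.
\end{enumerate}
\end{proposition}

\begin{proof}
The gerbe of $u$ carries a twisted vector bundle of constant rank divisible by $\ell^n$. After tensoring with a vector bundle from $S$, we may assume that it has trivial determinant, and rank $r$ say. So $u$ is the class of a torsor under $\mathcal G=\mathrm{SL}_r/\mu_{\ell^n}$.

Take a sum of many copies of a faithful representation of $\mathcal G$. Let $U$ be the set of stable points with trivial stabiliser in its projective space. The complement of $U$, and the boundary of $U/\mathcal G$ in the GIT quotient, have codimension as large as we like \cite{Tot99,ABM21}. A general section of the projective bundle associated with our torsor avoids this complement, so the torsor is pulled back from $U/\mathcal G$. We obtain a closed immersion
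\[
S\hookrightarrow Q=X\times\PP^M\times U/\mathcal G
\]
for some $M$, and $u$ extends to $Q$.

We have $\mathrm{Pic}(Q)=\mathrm{Pic}(X)\oplus\Z^2$. Since $\rH^1(\mathcal G,k)=0$, the varieties $Q$ and $X$ have the same $\rH^1(\cO)$, and they have the same global forms. By purity, $\Br(X\times\PP^M\times U)=\Br(X)$. The $\mathcal G$-torsor over the function field of $Q$ has a point over any extension splitting $u$. So a Brauer class of $Q$ which dies on the torsor is a multiple of $u$, by Amitsur's theorem. Thus $Q$ has properties (2) and (3).

Cut $Q$ down to dimension five by general hypersurfaces of high degree containing $S$. The result $Q_1$ is smooth \cite{AK79}. It is projective, since it misses the boundary. At each step, $\rH^j(\mathcal F(-m))=0$ for $j\le3$, $m\gg0$ and $\mathcal F$ locally free, by the finiteness theorem for local cohomology \cite[VIII 2.3]{SGA2} applied to the affine cone. So relative Hodge cohomology vanishes in degrees $\le3$, and hence so does relative cohomology with coefficients in $\mu_p$. For $\ell\neq p$ we use Deligne's weak Lefschetz theorem for general hypersurface sections \cite[Appendix]{Kat93}. Thus $Q_1$ has properties (2) and (3).

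The blow-up of $Q_1$ along $S$ has them too. Let $E$ be its exceptional divisor, and choose a very ample $\cO(1)$ congruent to $-E$ modulo $\ell^n$. Let $Z$ be the intersection of two general hypersurfaces of high degrees congruent to $1$ modulo $\ell^n$. Properties (2) and (3) persist for the same reasons. The cycle $(-E)^3$ pushes forward to $-[S]$. So (1) holds with $u_Z=-u$, by the projection formula, for which see \cite{Gro85} when $\ell=p$.
\end{proof}

\subsection{Raising the level}

Let $\gamma\in\rH^{2d-2}(X,\Z_\ell(d-1))$, viewed as a character of $\rH^3(X,\mu_{\ell^\infty})$. We say that $(S,u)$ \emph{represents $\gamma$ at level $n$} if $\int_S\beta\cup u=\gamma(\beta)$ for all $\beta\in\rH^3(X,\mu_{\ell^n})$.

\begin{theorem}\label{theo: finite}
Every $\gamma$ is represented at every level.
\end{theorem}

\begin{proof}
The group $\rH^3(X,\mu_\ell)$ injects into $\rH^3(Z,\mu_\ell)$, for a general complete intersection threefold $Z$ of high degree over an admissible extension. By Proposition \ref{prop: level one}(2) and duality, every character of $\rH^3(X,\mu_\ell)$ therefore comes from a pair $(S_1,u_1)$ with $u_1\in\rH^2(S_1,\mu_\ell)$. This settles level one.

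Suppose that $(S,u)$ represents $\gamma$ at level $n$. Take $(Z,u_Z)$ from Proposition \ref{prop: move}, and $Y_0/k'$ from Proposition \ref{prop: level one}(1). We claim that $u_Z|_{Y_0}$ lifts to $\mu_{\ell^{n+1}}$. By duality, this means that $\langle w,u_Z\rangle=0$ on $Y_0$ for every $w\in\rH^2(Y_0,\mu_\ell)$.

Such a $w$ comes from $Z_{k'}$. So its Brauer class is the sum of a class $w_X$ from $X_{k'}$ and a multiple of $u_Z$. We have $\langle u_Z,u_Z\rangle=0$, because the Artin--Tate pairing is alternating. Let $\beta\in\rH^3(X_{k'},\mu_{\ell^n})$ be the Bockstein of $w_X$. Then
\[
\langle w_X,u_Z\rangle=\pm\int_{Y_0}\beta\cup u_Z=\pm m\,\gamma(\mathrm{cores}\,\beta)=0,
\]
because $\beta$ dies in $\rH^3(X_{k'},\mu_{\ell^\infty})$. This proves the claim.

Regard $Y_0$ as a surface over $k$. After dividing by the unit $m[k':k]$, we obtain $u'\in\rH^2(Y_0,\mu_{\ell^{n+1}})$ whose reduction represents $\gamma$ at level $n$. The character $\gamma-\int_{Y_0}(\,\cdot\,)\cup u'$ of $\rH^3(X,\mu_{\ell^{n+1}})$ kills the image of $\rH^3(X,\mu_{\ell^n})$. So it factors through a character of $\rH^3(X,\mu_\ell)$, which comes from some $(S_1,u_1)$. The surface $Y_0\sqcup S_1$, with the classes $u'$ and the image of $u_1$, represents $\gamma$ at level $n+1$.
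\end{proof}

\section{The integral Tate conjecture}\label{sec: main}

\begin{theorem}\label{theo: main}
Let $X$ be a smooth projective variety of dimension $d$ over $k$, and $\ell$ any prime. Then $\rH^{2d-2}(X,\Z_\ell(d-1))$ is generated by the pushforwards of the groups $\rH^2(S,\Z_\ell(1))$, for surfaces $S\to X$.
\end{theorem}

\subsection{Proof of Theorem \ref{theo: main}}

We may assume that $X$ is geometrically connected. Replacing it by $X\times\PP^3$, we may also assume that $d\geq3$. By Nakayama's lemma, it suffices to show that each $\gamma$ is a pushforward modulo $\ell$.

Represent $\gamma$ at a very large level $N$, and apply Proposition \ref{prop: move} to obtain $(Z,u)$. We rename the field of definition of $Z$ as $k$, and choose $m$ satisfying Theorem \ref{theo: PL} and, if $\ell=p$, Theorem \ref{theo: domino}. It suffices to find a smooth member $Y_0$, over an admissible extension, on which $u$ modulo $\ell$ lifts to $\rH^2(Y_0,\Z_\ell(1))$.

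In what follows $c$ denotes a constant depending only on $X$ and $\ell$, and \emph{not on $N$}. It may grow from line to line. We write $A\lesssim A'$ if $\ell^cA\subset A'$.

\medskip
\emph{Step 1. Uniform bounds.}
Let $\cT=\rH^2(Y,\Z_\ell(1))/\mathrm{tors}\subset V$, for $Y$ the geometric generic member. By Proposition \ref{prop: move}(3), Theorem \ref{theo: domino} and Lemma \ref{lemma: exponent}, we have $\cT^\vee\lesssim\cT$, and $\ell^c$ kills the torsion in $\rH^2(Y,\Z_\ell(1))$ and $\rH^3(Y,\Z_\ell(1))$. The same bounds hold for every smooth member with the generic Newton polygon.

The lattice $\cT_Z=\cT\cap V_Z$ is the one coming from $Z$. By Proposition \ref{prop: move}(3), the torsion in the Frobenius coinvariants of $\cT_Z$ and of its dual is killed by $\ell^c$. Here we use that the Galois groups of admissible extensions have only finitely many images on $\rH^2(X_{\bar k},\Z_\ell(1))$.

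\medskip
\emph{Step 2. An almost invariant class.}
Let $n=N-c$. Then $u$ modulo $\ell^n$ lifts to a class $x\in\rH^2(Y,\Z_\ell(1))$, and $(\sigma-1)x\in\ell^n\cT$ for all $\sigma\in G$. The form $(x,\cdot)$ on $\cT_Z$ is invariant modulo $\ell^n$, hence congruent modulo $\ell^{n-c}$ to an invariant form. Since $\cT^\vee\lesssim\cT$, we may decrease $n$ by $c$ and change $x$ so that its component in $V_Z$ is $G$-invariant. Put $y=\ell^{-n}x$. Then
\[
(\sigma-1)y\in\cT\cap V'\qquad(\sigma\in G).
\]

The quotient of $\Lambda$ by the image of $\cT$ embeds in the torsion of $\rH^3(Z_{\bar K},\Z_\ell(1))$, which is $\Br(Z_{\bar K})[\ell^\infty]$ modulo its divisible part. The class of $y$ lies in $\Lambda$, and maps to $\pm\ell^{N-n}\partial u$. By Proposition \ref{prop: move}(2),
\[
\Lambda\lesssim\Z_\ell y+\cT+V_Z.
\]
Recall that $\Lambda=\ell^jM^\vee$. Applying $s_\delta-1$ to $\ell^j\delta\in\Lambda$ gives $\ell^{j+c}\delta\in\cT$, so $j\geq-c$. Also $\ell^{-j}\delta\in\cT^\vee\lesssim\cT$, so $j\le c$. Hence
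\begin{equation}\label{eqn: lattices}
M\lesssim\cT,\qquad M^\vee\lesssim\Z_\ell y+\cT+V_Z.
\end{equation}

The vector $e=(\sigma-1)y$ pairs integrally with $\cT$, and is orthogonal to $V_Z$. Since $\sigma$ is an isometry, $2(e,y)=-(e,e)$ is integral too. So \eqref{eqn: lattices} gives
\begin{equation}\label{eqn: displacement}
\ell^c(\sigma-1)y\in M.
\end{equation}

\medskip
\emph{Step 3. An invariant class.}
Take $\sigma$ and $x_\delta$ from Lemma \ref{lemma: resolvent}. By \eqref{eqn: lattices} we can write
\[
\ell^cx_\delta=\lambda_\delta y+t_\delta+z_\delta,\qquad\lambda_\delta\in\Z_\ell,\quad t_\delta\in\cT,\quad z_\delta\in V_Z.
\]
Applying $\sigma-1$ shows that $(\sigma-1)z_\delta\in\cT_Z$, once $c$ is large enough. By Step 1, after increasing $c$ and changing $t_\delta$, we may assume that $z_\delta\in V_Z^G$. We now fix $c$ so that both this and \eqref{eqn: displacement} hold.

By \eqref{eqn: displacement}, $\ell^cy$ is congruent modulo $V_Z^G$ to a finite sum $\sum a_\delta x_\delta$ with $a_\delta\in\Z_\ell$. Thus
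\[
\Big(\ell^{2c}-\sum a_\delta\lambda_\delta\Big)y\in\cT+V_Z^G.
\]
Either some $\lambda_\delta$ has valuation at most $2c$, or the coefficient on the left has valuation exactly $2c$. In both cases, the set $x+\ell^{n-2c}\cT$ meets $\Q_\ell x_\delta+V_Z^G$ for some $\delta$.

By Lemma \ref{lemma: resolvent} and Chebotarev's theorem, there is a member $Y_0$ over an admissible extension $k'$, in any given dense open set, whose Frobenius fixes a vector $x'\in x+\ell^{n-2c}\cT$.

\medskip
\emph{Step 4. Specialisation.}
Put $n'=n-2c$, and let $\cT_0$ be the analogue of $\cT$ for $Y_{0,\bar k}$. The vector $x'$ specialises to a Frobenius invariant element of $\cT_0[1/\ell]$, and
\[
(x',w)\equiv(u,w)\pmod{\ell^{n'}}\qquad(w\in\cT_0).
\]
For $\ell\neq p$ this is smooth and proper base change. For $\ell=p$, shrink the base so that the Newton polygon is constant and crystalline cohomology commutes with base change. The crystalline class of $x'$ extends rationally over the absolute integral closure of the base. It is integral and congruent to $u$ at the generic point, and hence everywhere.

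Choose $x_0\in\rH^2(Y_{0,\bar k},\Z_\ell(1))$ lifting $u$ modulo $\ell^{n'}$. Then $x'-x_0\in\ell^{n'}\cT_0^\vee\subset\ell^{n'-c}\cT_0$. So $x'$ comes from an integral class congruent to $u$ modulo $\ell^{n'-c}$. Frobenius changes this class by a torsion element divisible by $\ell^{n'-c}$, which is zero for $N$ large. The class therefore comes from $\rH^2(Y_0,\Z_\ell(1))$.

Its difference with $u$ lies in $\rH^1(k',\rH^1(Y_{0,\bar k},\mu_{\ell^{n'-c}}))$. For $N$ large, the image of $\rH^1(Y_{0,\bar k},\mu_{\ell^{n'-c}})$ in $\rH^1(Y_{0,\bar k},\mu_\ell)$ is the image of $\rH^1(Y_{0,\bar k},\Z_\ell(1))$. So this difference also lifts modulo $\ell$. Hence $u$ modulo $\ell$ lifts to $\rH^2(Y_0,\Z_\ell(1))$, as required. \qed

\subsection{One-cycles and zero-cycles}

For a surface $S$ over $k$, the Tate conjecture for divisors is equivalent to the finiteness of $\Br(S)$, and to the bijectivity of $\mathrm{Pic}(S)\otimes\Z_\ell\to\rH^2(S,\Z_\ell(1))$ for one or for all primes $\ell$, including $p$ \cite{Mil75}. If $S$ is fibred over a curve with smooth generic fibre, it is also equivalent to the finiteness of the Tate--Shafarevich group of the Jacobian of that fibre \cite{Gro68}. Theorem \ref{theo: main} therefore gives:

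\begin{corollary}\label{cor: tate}
The Tate conjecture for divisors on surfaces over finite fields of characteristic $p>2$ is equivalent to the surjectivity of \eqref{eqn: cycle} for all smooth projective $X$ over such fields and all primes $\ell$. It is also equivalent to the same statement for $\ell=p$ alone.
\end{corollary}

The passage to zero-cycles is Saito's argument \cite{Sai89,CT99}. We give it in flat cohomology, so as to cover the $p$-part.

\begin{corollary}\label{cor: BM}
Assume the Tate conjecture for divisors on surfaces over finite fields of characteristic $p>2$. Let $\mathcal V$ be a smooth projective geometrically integral variety over a global function field $\mathcal K$ of characteristic $p$, with a regular projective model $X$. Let $(z_v)$ be a family of zero-cycles over the completions $\mathcal K_v$ which is orthogonal to $\Br(\mathcal V)$.

Then for every $n\geq1$ there is a zero-cycle $z$ on $\mathcal V$ such that $z-z_v$ is orthogonal to $\Br(\mathcal V_{\mathcal K_v})[n]$ for every $v$. If the $z_v$ have degree one, then $\mathcal V$ has a zero-cycle of degree one.
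\end{corollary}

\begin{proof}
Consider the localisation sequence
\[
\rH^2(\mathcal V,\Q/\Z(1))\to\bigoplus_v\rH^3_{X_v}(X,\Q/\Z(1))\to\rH^3(X,\Q/\Z(1)).
\]
The summands in the middle are unchanged by completion at $v$ \cite[Theorem 5.4.4]{CS24}. For the ring of integers of a local field, $\rH^3(\Q/\Z(1))$ with support in the closed point is $\Q/\Z$. So $z_v$ defines a character of the summand at $v$. Its composite with the boundary map from $\rH^2(\mathcal V_{\mathcal K_v},\Q/\Z(1))$ is the local Brauer--Manin pairing.

The sum of these characters kills the image of $\rH^2(\mathcal V,\Q/\Z(1))$. It therefore comes from a character $\gamma$ of $\rH^3(X,\Q/\Z(1))$. By Corollary \ref{cor: tate}, $\gamma$ is congruent modulo $n$ to the class of a one-cycle on $X$. Let $z$ be its generic fibre. Vertical curves pair trivially with boundaries, so $z$ has the required property.

Taking constant Brauer classes gives $\deg z\equiv\deg z_v\bmod n$. The last claim follows on taking $n$ to be the degree of a closed point of $\mathcal V$.
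\end{proof}

A regular projective model exists whenever $\dim\mathcal V\le2$, by \cite{CP09}.

\end{document}
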